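\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{lemma*}{Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Exponential and Double Exponential Growth\\ of the Perimeter of Vortex Patches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Elgindi and Jeong constructed a compactly supported vortex patch, smooth away from the origin, which spirals linearly in time. Patches with linearly growing perimeter have been found since. We construct a patch of unit strength in the plane, made of finitely many petals and smooth away from the origin, whose velocity stays Lipschitz and whose perimeter grows at least exponentially for all time. We also show that $C^\infty$ patches of opposite signs which touch each other can have double exponential perimeter growth, matching the form of the upper bound.
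\end{abstract}

\tableofcontents

\section{Introduction}

We consider the two-dimensional Euler equation
\[
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega .
\]
If $\omega_0$ is the indicator function of a bounded set, then the Yudovich solution is the indicator function of a moving set $\Omega(t)$, called a vortex patch. Some patches never change their shape: discs, ellipses, and the $m$-fold symmetric rotating patches of Burbea (\cite{Bu,HMV,HMW}). In simulations, however, patches commonly shed long filaments (\cite{Dr}), and the simplest measure of this process is the perimeter $|\partial\Omega(t)|$. For smooth patches, the estimates of Chemin \cite{Ch} and Bertozzi--Constantin \cite{BC} give $|\partial\Omega(t)|\le\exp(Ce^{Ct})$.

The known lower bounds are much smaller. Elgindi and Jeong \cite[Theorem 2]{SVP2} found a compactly supported patch, $C^\infty$ away from the origin, whose boundary winds $ct$ times around the origin and so meets every line through it at least $ct-c'$ times. They left open whether its perimeter is unbounded. Growth of the perimeter was then obtained on finite time intervals by Choi and Jeong \cite{CJ}, and for all time on a half cylinder by Choi, Jeong and Lim \cite{CJL}. In the plane, Drivas, Elgindi and Jeong \cite{DEJ} proved $|\partial\Omega(t)|\ge ct$ for a smooth patch with several components, and Brownfield \cite{Br} did so for a smooth simply connected one. Double exponential growth is known for other quantities: for the vorticity gradient in the disc and the half-plane (\cite{KS,Z}; see also the preprint \cite{CZ} on the whole plane), and for the curvature of patches touching a wall (\cite{KL}). To our knowledge, no superlinear lower bound on the perimeter as $t\to\infty$ has been proved, with or without a wall. This paper gives two such bounds.

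The first and main result, Theorem \ref{thm:exp}, strengthens the spiral theorem of \cite{SVP2}. We construct a patch of unit strength in $\R^2$, consisting of $m$ petals which meet at the origin and are $C^\infty$ elsewhere, such that
\[
ce^{ct}\le|\partial\Omega(t)|\le\exp(Ce^{Ct})\qquad\text{for all }t\ge0 .
\]
The boundary still winds linearly in time, and it meets every ray from the origin exponentially many times. The mechanism is the stretching near the saddle points of a rotating patch, whose strength can be made independent of $m$. In an $m$-fold symmetric flow, on the other hand, $\log|x|$ changes along trajectories at a rate $O(1/m)$. A copy of the rotating patch of size $r$ therefore evolves almost undisturbed for a time of order $m\log(1/r)$. When $m$ is large, the stretching gained in this time outweighs the factor $r$. We use a sequence of such copies, one after another.

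The second result, Theorem \ref{thm:dexp}, allows two signs. We find four $C^\infty$ patches of strengths $\pm1$, touching in pairs along an axis, each of which satisfies
\[
\exp\exp\big(\tfrac2\pi t-\sqrt t\,\big)\le|\partial\Omega(t)|\le\exp(Ce^{Ct})\qquad\text{for all large }t .
\]
Equivalently, these are two disjoint smooth patches in the half-plane, in the sense of \cite{KRYZ}. The contraction towards the origin that we use is due to Kiselev--\v Sver\'ak \cite{KS} and Zlato\v s \cite{Z}. What we add is a proof that it ejects a double exponential number of filaments, and that they travel far enough to contribute to the length.

Both examples are singular in some sense. The patch of Theorem \ref{thm:exp} satisfies scale-invariant bounds at the origin, but it does not have the $C^{1,\alpha}$ corners of the example in \cite{SVP2}, and we say nothing about that particular example. In Theorem \ref{thm:dexp} the contact between the patches is essential. We do not obtain superlinear growth for a single everywhere smooth patch in the plane.

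\subsection*{Outline of the paper}

Section \ref{sec:prelim} contains the notation and the upper bound for both examples. In Section \ref{sec:rot} we construct rotating patches with estimates uniform in $m$. Theorems \ref{thm:exp} and \ref{thm:dexp} are stated and proved in Sections \ref{sec:exp} and \ref{sec:dexp}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notations and definitions}

\begin{itemize}
\item We write $K(x)=x^\perp/(2\pi|x|^2)$ with $x^\perp=(-x_2,x_1)$, so that $u=K*\omega$. The flow of $u$ is $\Phi_t$. We use the Yudovich theory freely (see \cite{MB}), as well as the bound $\|K*f\|_{L^\infty}\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}$.
\item $B_x(r)$ is the disc with center $x$ and radius $r$, $\T=\R/2\pi\mathbb Z$, and $s_\pm=\max(\pm s,0)$.
\item A set or function is $m$-fold symmetric if it is invariant under the rotation by $2\pi/m$. The winding number of an arc avoiding the origin is the increment of the polar angle along it, divided by $2\pi$.
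\item For $m$-fold symmetric objects we set $\delta=1/m$ and use the \emph{cylinder coordinates}
\[
(\xi,\eta)=(m\theta,\,m\log r)\in\T\times\R .
\]
\end{itemize}

Let $\omega$ be bounded, compactly supported and $m$-fold symmetric, with $m\ge3$. Summing the logarithmic kernel over the rotations, we find that $\Psi=m^2\Delta^{-1}\omega$ is given, up to a constant, by
\begin{equation}\label{eq:green}
\Psi(\xi,\eta)=\int_{\T\times\R}G(\xi-\xi',\eta-\eta')\,e^{2\delta\eta'}\omega(\xi',\eta')\,d\xi'd\eta',\qquad G=\frac1{2\pi}\log|1-e^{\eta+i\xi}| .
\end{equation}
Trajectories solve
\begin{equation}\label{eq:traj}
(\dot\xi,\dot\eta)=e^{-2\delta\eta}(\partial_\eta\Psi,-\partial_\xi\Psi).
\end{equation}
The gradient of $G$ is locally integrable and equals $(0,\frac1{2\pi}\one_{\eta>0})+O(e^{-|\eta|})$ for $|\eta|\ge1$. Since $2\delta\le\frac23$, we get $|\dot\eta|\le C\|\omega\|_{L^\infty}$ and $|\dot\xi|\le Cm\|\omega\|_{L^\infty}$. That is, with an absolute constant $C_*$,
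\begin{equation}\label{eq:radial}
|u(x)|\le C_*\|\omega\|_{L^\infty}|x|,\qquad \Big|u(x)\cdot\frac{x}{|x|}\Big|\le\frac{C_*}{m}\|\omega\|_{L^\infty}|x| .
\end{equation}
The first of these bounds is well known; see \cite{EJ}.

\subsection*{A well-posedness result}

Let $\rho(x)$ be either $1$ or $|x|$. We call a bounded, compactly supported function $\omega_0$ \emph{$\rho$-regular} if the following holds for some $c>0$, with bounds that are uniform in $x\ne0$. After rescaling $B_x(c\rho(x))$ to unit size and making a change of variables which is bounded in $C^2$ together with its inverse, $\omega_0$ is locally constant off the graphs of at most three functions $F_1\le F_2\le F_3$. These functions are bounded in $C^2$, and the functions $(F_{i+1}-F_i)^{1/4}$ are Lipschitz.

\begin{theoremA}
Let $\omega_0$ be $\rho$-regular. If $\rho=|x|$, assume also that $\omega_0$ is $m$-fold symmetric with $m\ge3$. Then $\|\nabla u(t)\|_{L^\infty}\le Ce^{Ct}$ for all $t\ge0$. In particular, $\Phi_t$ multiplies lengths by at most $\exp(Ce^{Ct})$.
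\end{theoremA}

This is a variant of the results of \cite{Ch,BC} and of their scale-invariant version in \cite{SVP1}. We give the proof, which follows the same method, because our graphs may touch or nearly touch. We need the following commutator estimate.

\begin{lemma*}[Bertozzi and Constantin \cite{BC}]
For $f\in C^{1/2}(\R^2)$ and bounded, compactly supported $g$, the function $\int\nabla K(x-y)(f(x)-f(y))g(y)\,dy$ has $C^{1/2}$ seminorm at most $C[f]_{C^{1/2}}(\|\nabla K*g\|_{L^\infty}+\|g\|_{L^\infty})$.
\end{lemma*}

\begin{proof}[Proof of Theorem A]
\emph{Step 1: tangent fields.} In one of the charts, let $X=(1,Z)$. Here $Z$ equals $F_i'$ on the $i$-th graph, is affine in the vertical variable between consecutive graphs, and is independent of that variable elsewhere. In a gap of height $d$ we have $|\nabla Z|\le C(1+|d'|/d)$. The integral of $|d'/d|^4$ over the gap is $256\int|(d^{1/4})'|^4$. So $X$ is bounded in $W^{1,4}\subset C^{1/2}$. (If graphs touch, translate them apart and pass to the limit.) By tangency, $\operatorname{div}(\omega_0X)=\omega_0\operatorname{div}X$.

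Take a covering by such balls with bounded overlap, and split it into finitely many families of disjoint balls. Cutting off, rescaling and summing within each family, we obtain fields $X^1,\dots,X^J$ for which
\[
N=\max_j\Big(\sup_x\frac{|X^j(x)|}{\rho(x)}+\sup_{x\ne y}\frac{|X^j(x)-X^j(y)|}{(\rho(x)+\rho(y))^{1/2}|x-y|^{1/2}}\Big)<\infty,\qquad I=\inf_x\max_j\frac{|X^j(x)|}{\rho(x)}>0 .
\]
Moreover, the functions $f^j=\operatorname{div}(\omega X^j)$ satisfy at $t=0$
\begin{equation}\label{eq:f}
\|f^j\|_{L^4(B_x(\rho(x)))}\le Ce^{Ct}\rho(x)^{1/2}.
\end{equation}

If $\rho=|x|$, multiply $\omega_0$ by a radial cutoff vanishing near the origin. In both cases, mollify with a radial kernel at a much smaller scale. By the Friedrichs commutator lemma, \eqref{eq:f} is preserved with a uniform constant. By the stability of Yudovich solutions, it is therefore enough to prove the estimate for smooth $\omega$, with constants depending only on the bounds above and on $\|\omega_0\|_{L^1\cap L^\infty}$.

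Transport the fields by $(\partial_t+u\cdot\nabla)X^j=X^j\cdot\nabla u$, and let $N(t)$, $I(t)$ be the corresponding quantities. Each $f^j$ is constant along trajectories. Since $|u|\le C\rho$, the bound \eqref{eq:f} holds for all $t\ge0$. For a cutoff $\chi$ and $v=K*(\chi\omega)$, an integration by parts gives, omitting the index $j$,
\begin{equation}\label{eq:ident}
X\cdot\nabla v(x)=\int\big((X(x)-X(y))\cdot\nabla\big)K(x-y)\,(\chi\omega)(y)\,dy+K*(\chi f+\omega X\cdot\nabla\chi)(x).
\end{equation}

\emph{Step 2: growth of $N$ and $1/I$.} Fix $x_0$ and rescale so that $\rho(x_0)=1$. Take $\chi=1$ on $B_{x_0}(\frac35)$, supported in $B_{x_0}(\frac45)$. The field $u-v$ is bounded and harmonic in $B_{x_0}(\frac35)$, so its derivatives are bounded in $B_{x_0}(\frac12)$. The divergence and curl of $v-\chi u$ are products of $\nabla\chi$ and $u$, so $\|\nabla v\|_{L^\infty}\le C(1+\|\nabla u\|_{L^\infty})$. Extend $X$ from the support of $\chi$ to a $C^{1/2}$ field on $\R^2$. We apply the commutator estimate to the first term of \eqref{eq:ident}, and the bound $K*:L^4\to \dot C^{1/2}$ to the second. This gives
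\[
\|X\cdot\nabla u\|_{C^{1/2}(B_{x_0}(1/2))}\le C(1+\|\nabla u\|_{L^\infty})N+Ce^{Ct}.
\]
Pairs with $|x-y|\ge\rho(x)/2$ are controlled by the first term in $N$. Along trajectories, the logarithms of $\rho(x)$, $|x-y|$ and $|X|$ change at rates at most $C(1+\|\nabla u\|_{L^\infty})$. Gronwall's inequality now yields
\begin{equation}\label{eq:NI}
N(t)+I(t)^{-1}\le Ce^{CV(t)},\qquad V(t)=\int_0^t(1+\|\nabla u\|_{L^\infty})\,dt' .
\end{equation}

\emph{Step 3: the Lipschitz bound.} With the same normalization, take instead a cutoff at radius $\epsilon\le\frac14$ around $x_0$. Then $|\nabla(u-v)(x_0)|\le C\log(1/\epsilon)$, and \eqref{eq:ident} gives
\[
|X\cdot\nabla v(x_0)|\le C\epsilon^{1/2}(N+e^{Ct})+C|X(x_0)| .
\]
Choose $j$ with $|X^j(x_0)|\ge I$, and take $\epsilon^{1/2}=I/(2N+2e^{Ct})$. Then one directional derivative of $v$ at $x_0$ is bounded by $C$. The divergence and curl of $v$ are bounded too, so $|\nabla v(x_0)|\le C$. By \eqref{eq:NI} we conclude that $V'\le C(1+V)$, which proves the theorem.
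\end{proof}

\section{Rotating patches}\label{sec:rot}

Rotating patches near the disc were constructed in \cite{Bu,HMV}, and the saddle points of their flow are described in \cite{HMW}. We need a version which is uniform in $m$. We also allow a weak point vortex at the origin, which will stand for all the smaller scales.

\begin{proposition}\label{prop:rot}
There are absolute constants $\lambda,\tau,L,\gamma_*,m_*>0$ with the following property. For $m\ge m_*$ and $|\gamma|\le\gamma_*$ there is a smooth even function $h$ on $\T$, with $|h|\le\frac1{20}$, such that the $m$-fold symmetric domain $D=\{\eta<h(\xi)\}\cup\{0\}$ has area $\pi$ and rotates rigidly under the velocity $K*\one_D+2\pi\delta\gamma K$. Moreover $\|\nabla (K*\one_D)\|_{L^\infty}\le L$, and the following hold in the co-rotating frame.
\begin{enumerate}
\item[(i)] Particles on $\partial D$ satisfy $\dot\xi\ge\frac18$.
\item[(ii)] There is a box $Q\subset\{|\xi|<1,\ \frac14<\eta<\frac34\}$ with smooth coordinates $(p,q)\in[-1,1]^2$, in which the flow is $\dot p=-A(p,q)p$, $\dot q=B(p,q)q$, where $A,B\ge\lambda$.
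\item[(iii)] A particle starting on the side $q=\pm1$ of $Q$ satisfies $\pm\xi>4$ after time $\tau$, where $\xi$ is lifted to $\R$.
\end{enumerate}
The function $h$ and the coordinates $(p,q)$ depend continuously on $\gamma$ in every $C^j$.
\end{proposition}

\begin{proof}
We treat $\delta$ as a continuous parameter near $0$, interpreting formulas at $\delta=0$ by continuity. Let $E$ be the space of even continuous functions on $\T$ with mean zero. For small $a\in E$ set $h=\frac1{2\delta}\log(1+2\delta a)$. Then $\partial D$ is the curve $r^2=1+2\delta a$, and $D$ has area $\pi$. By \eqref{eq:green}, in the frame rotating with angular speed $\frac12-\delta c$, trajectories solve \eqref{eq:traj} with
\[
\Psi=c\,\frac{e^{2\delta\eta}-1}{2\delta}+\Psi_0(\eta)+\gamma\eta+\varphi,\qquad
\varphi=\int_\T\int_0^{h(\xi')}G(\xi-\xi',\eta-\eta')e^{2\delta\eta'}d\eta'd\xi' .
\]
Here $\Psi_0$ is the $C^1$ function which vanishes for $\eta\le0$ and satisfies $\Psi_0''=-e^{2\delta\eta}$ for $\eta>0$. The domain rotates rigidly if $\Psi$ is constant on its boundary, that is, if
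\[
F(a,c,\delta,\gamma):=ca+\Pi\big[\Psi_0(h)+\gamma h+\varphi(\cdot,h(\cdot))\big]=0,
\]
where $\Pi$ subtracts the mean.

\emph{Existence.} At $\eta=h(\xi)$, the inner integral in $\varphi$ equals $\int_{y-y'}^{y}G(\xi-\xi',z)e^{2\delta(y-z)}dz$, with $y=h(\xi)$ and $y'=h(\xi')$. Its derivatives in $y,y'$ are continuous for $\xi\neq\xi'$ and bounded by $C(1+|\log|\xi-\xi'||)$. Hence $F$ is differentiable in $a\in E$, and $\partial_aF$ is continuous in all variables in the operator norm. Since $G(\xi,0)=-\frac1{2\pi}\sum_{j\ge1}j^{-1}\cos j\xi$, we have
\[
\partial_aF(0,c,0,0)\cos j\xi=\Big(c-\frac1{2j}\Big)\cos j\xi .
\]
This operator is $c\,\mathrm{Id}$ plus a compact operator. For $c=\frac12$ it is therefore invertible on the subspace $E'\subset E$ orthogonal to $\cos\xi$.

We have $F(0,c,\delta,\gamma)=0$. As in \cite{CR}, consider
\[
\epsilon^{-1}F(\epsilon(\cos\xi+v),c,\delta,\gamma)=\int_0^1\partial_aF(s\epsilon(\cos\xi+v),c,\delta,\gamma)(\cos\xi+v)\,ds,\qquad v\in E' .
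\]
This expression and its derivative in $(v,c)$ are continuous up to $\epsilon=0$. At $v=0$, $c=\frac12$, $\epsilon=\delta=\gamma=0$, it vanishes and that derivative is invertible. The implicit function theorem gives solutions $(v,c)$ depending continuously on small $(\epsilon,\delta,\gamma)$.

\emph{Regularity.} In cylinder coordinates, $\Delta\varphi$ is bounded and supported in $|\eta|\le C|\epsilon|$. So $\nabla\varphi$ is bounded in $C^{1/2}$ and small in $L^\infty$. Thus $\partial_\eta\Psi\ge\frac14$ for $|\eta|\le\frac1{20}$. This gives (i), and shows that the level curve $\eta=h(\xi)$ is uniformly $C^{1,1/2}$. The function $\Delta\Psi$ is smooth on either side of this curve. By the Schauder estimates for volume potentials, if $h\in C^{j,1/2}$ with $j\geq1$, then $\Psi$ is $C^{j+1,1/2}$ up to the curve from each side, and so $h\in C^{j+1,1/2}$. All derivatives of $h$ are therefore uniformly bounded, and continuity in $C^j$ follows by interpolation.

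It also follows that $|\nabla\varphi|+|\nabla^2\varphi|\le C\min(1,e^\eta)$. The stream function of $\one_D-\one_{B_0(1)}$ is $\delta^2\varphi$, and its Cartesian Hessian is bounded by $Ce^{-2\delta\eta}(|\nabla\varphi|+|\nabla^2\varphi|)$. This gives the constant $L$.

\emph{The saddle.} First let $\delta=\gamma=0$. As $\epsilon\to0^+$ we have $c\to\frac12$ and
\[
\Psi=c\eta-\tfrac12\eta^2-\tfrac\epsilon2e^{-\eta}\cos\xi+o(\epsilon)\qquad\text{in }C^2(\{\tfrac14\le\eta\le\tfrac34\}).
\]
In this band $\Psi(\xi,\cdot)$ is strictly concave, with an interior maximum value $M(\xi)$. The function $M$ is even and equals $\mathrm{const}-\frac\epsilon2e^{-1/2}\cos\xi+o(\epsilon)$ in $C^2$. Fix $\epsilon>0$ small. Then $M$ has a unique minimum on $\T$, which is at $\xi=0$ and is nondegenerate. It corresponds to a saddle of $\Psi$. Over $0<|\xi|<2\pi$, the level set $\Psi=M(0)$ in the band consists of two graphs, on which $\dot\xi=\partial_\eta\Psi$ has opposite signs. So the two unstable branches of the saddle run to $\xi=2\pi$ and $\xi=-2\pi$.

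Choose coordinates in which the local stable and unstable manifolds are $q=0$ and $p=0$, with $q>0$ on the branch running to $2\pi$. Then (ii) holds in a small box, after scaling $p$ and $q$. Choose $\tau$ so that the points $(0,\pm1)$ reach $\pm\xi>5$ at time $\tau$. Then (iii) holds once the box is narrowed in the $p$ direction. Finally, the vector field in the band depends continuously on $(\delta,\gamma)$ in every $C^j$, and hence so do the saddle and its local invariant manifolds. So (ii) and (iii) persist for small $(\delta,\gamma)$, with a slightly smaller $\lambda$.
\end{proof}

\section{Exponential growth in infinite time}\label{sec:exp}

\begin{theorem}\label{thm:exp}
Let $k\ge2$ be an integer and let $m\ge C_\sharp k$, where $C_\sharp$ is an absolute constant. There is a bounded, $m$-fold symmetric patch $\Omega_0\subset\R^2$, arbitrarily close to the unit disc in measure, with the following properties.
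\begin{enumerate}
\item[(a)] $\Omega_0$ is a union of $m$ Jordan domains whose closures meet only at the origin, and $\one_{\Omega_0}$ is $|x|$-regular. The boundary has finite length, and its arcs have bounded winding numbers. Away from the origin it is $C^\infty$, and its arclength parametrization $z$ satisfies $|z^{(j)}|\le C|z|^{1-j}$ for $1\le j\le k$.
\item[(b)] For all $t\ge0$, the solution with initial vorticity $\one_{\Omega_0}$ satisfies
\[
ce^{ct}\le|\partial\Omega(t)|\le\exp(Ce^{Ct}).
\]
\item[(c)] For all large $t$, the boundary $\partial\Omega(t)$ contains an arc with winding number at least $ct$, and it meets every ray from the origin in at least $e^{ct}$ points of the annulus $\{e^{-Ct}\le|x|\le e^{-ct}\}$.
\end{enumerate}
Here $c,C>0$ depend only on $\Omega_0$.
\end{theorem}

We start from nested rotating patches, alternately filled and empty, and convert them into petals by adding thin corridors and removing thin slits. (For nested patches at distant scales see \cite{Co}. Thin corridors are a familiar device, used for instance in \cite{FGL}.) Near each saddle the boundary oscillates across the stable manifold. That such oscillations make a $C^k$ curve lengthen exponentially is an idea from smooth dynamics; see Yomdin \cite{Yo}.

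\subsection*{The initial patch}

Fix an absolute constant $\epsilon_0>0$ with $C_*\epsilon_0\le\frac1{10}$ and $(L+1)\epsilon_0\le\frac1{100}$. We assume
\begin{equation}\label{eq:m}
m\ge\max\Big(m_*,\,12,\,\frac{32k}{\lambda\epsilon_0}\Big),
\end{equation}
and take $\Lambda$ large depending on $m$ and $k$. Set $r_0=1$, and for $n\ge1$
\[
r_n=e^{-2^n\Lambda},\qquad R_n=r_n^{-1/2},\qquad T_n=\epsilon_0m\log R_n,\qquad N_n=\big\lfloor e^{\lambda(T_n/2-\tau)/k}\big\rfloor,
\]
\[
\gamma_n=\frac m2\sum_{j>n}(-1)^{j-n}\frac{r_j^2}{r_n^2}.
\]
Let $D_0$ be the unit disc and $h_0=0$. For $n\ge1$, let $D_n$ and $h_n$ be given by Proposition \ref{prop:rot} with $\gamma=\gamma_n$. Let $Q_n$ be the corresponding box, dilated by $r_n$ and, if $n$ is odd, reflected by $\xi\mapsto-\xi$. The patch will be a small modification of
\[
\bar\omega=\sum_{n\ge0}(-1)^n\one_{r_nD_n},
\]
which takes only the values $0$ and $1$.

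We work on the cylinder. The $n$-th \emph{block} is the set $|\eta-m\log r_n|\le2$. In it we use the coordinate $\zeta=\eta-m\log r_n-h_n(\xi)$. Thus $\partial(r_nD_n)$ is the circle $\zeta=0$, and $Q_n\subset\{\zeta>\frac15\}$. Fix an odd, nonincreasing function $g$ on $[-2,2]$ which vanishes exactly on $[-1,1]$, with $g(-2)=\frac1{10}$, $g'(2)\ne0$ and $|g|^{1/4}$ smooth. Fix also $b\ge0$ with $b^{1/4}$ smooth, $b(\xi)=1$ for $\xi\le1$, and $b(\xi)=0$ for $\xi\ge\frac32$.

\emph{The first side.} Let $\Gamma$ be a smooth simple curve descending from $(0,3)$ to $\eta=-\infty$, which follows the line $\xi=0$ outside the blocks. In the $n$-th block we require that it
\begin{itemize}
\item makes no net turn around the cylinder;
\item meets $Q_n$ exactly in the stable manifold $q=0$, if $n\ge1$;
\item meets the band $|\zeta|\le\frac1{10}$ exactly in the graph $\zeta=g((-1)^n\xi)$, $|\xi|\le2$.
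\end{itemize}
Since the $\gamma_n$ are small, the blocks with $n\ge1$ of the same parity can be taken to be small smooth deformations of a single picture. So $\Gamma$ has uniformly smooth tubular coordinates. We choose their transversal direction to be $\partial_\zeta$ along the graphs above.

\emph{The second side.} The curve $\Gamma'$ starts on the left of $\Gamma$ and follows it at a small transversal distance $w>0$, except along the graphs. The function $w$ is constant in each block, and $w^{1/4}$ is smooth with bounded derivatives. In an even block $\Gamma'$ arrives on the left of $\Gamma$, that is, above the graph. It then follows successively
\begin{equation}\label{eq:strands}
\begin{aligned}
\zeta&=g_+(\xi)+wb(\xi) &&(|\xi|\le2),\\
\zeta&=0 &&(2\le\xi\le2\pi-2),\\
\zeta&=-g_-(\xi)-wb(-\xi) &&(|\xi|\le2).
\end{aligned}
\end{equation}
These pieces join smoothly. The first lies strictly above $\Gamma$ and the third strictly below. So $\Gamma'$ goes once around the cylinder and leaves on the right of $\Gamma$. In an odd block we use the mirror image, so $\Gamma'$ goes around in the opposite direction and returns to the left.

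Join $\Gamma$ and $\Gamma'$ at the top by a smooth cap. The region between them is simply connected, so it lifts to $m$ Jordan domains in the plane, whose closures meet only at the origin. It begins as a thin corridor, opens into the whole annulus below $\partial D_0$ minus a thin slit, narrows to a corridor at $\partial(r_1D_1)$, and so on. Its indicator function differs from $\bar\omega$ only on strips of width $O(w)$.

\emph{The oscillations.} Fix $\chi\in C_c^\infty((-1,1)^2)$ equal to $1$ on $[-\frac12,\frac12]\times\{0\}$. In each $Q_n$, apply to the region above the diffeomorphism
\[
(p,q)\mapsto\big(p,\ q+N_n^{-k}\chi(p,q)\sin(2\pi N_np)\big),
\]
and let $\Omega_0$ be the resulting set. These maps are close to the identity in $C^1$ and uniformly bounded in $C^k$. Finally, we take $w$ to decrease so quickly that
\begin{equation}\label{eq:thin}
\big|\{\one_{\Omega_0}\ne\bar\omega\}\cap B_0(r_{n-1}/2)\big|\le r_n^{m+2}\qquad(n\ge1).
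\end{equation}

\subsection*{Decoupling of the scales}

\begin{lemma}\label{lem:dec}
Let $n\ge1$ and rescale space so that $r_n$ becomes $1$. If $n$ is odd, pass also to the frame rotating with angular speed $\frac12$ and reflect across the horizontal axis. Let $\bar\Phi_t$ be the flow of the rotating solution of Proposition \ref{prop:rot} with $\gamma=\gamma_n$. Then
\[
|\Phi_t(x)-\bar\Phi_t(x)|\le R_n^{-m/10}\qquad\text{for }\tfrac12\le|x|\le2,\quad 0\le t\le T_n .
\]
\end{lemma}

\begin{proof}
The rescaling leaves the equation and the time variable unchanged. We drop the index $n$ from $R,T,D,\gamma$. By \eqref{eq:radial} and the choice of $\epsilon_0$, for $t\le T$,
\begin{equation}\label{eq:drift}
R^{-1/10}|x|\le|\Phi_t(x)|,\ |\bar\Phi_t(x)|\le R^{1/10}|x| .
\end{equation}

\emph{Step 1: the field of the other scales.} Write
\[
\omega_0=(-1)^n\one_D+\omega^{\rm err}_0+\omega_0^{\rm ext},\qquad\omega_0^{\rm err}=(\omega_0-\bar\omega)\one_{B_0(R/2)},
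\]
and transport each term by $\Phi_t$. By \eqref{eq:thin} we have $\|\omega^{\rm err}\|_{L^1}\le R^{-2m}$, so $|K*\omega^{\rm err}|\le CR^{-m}$.

Let $\iota=0$ for even $n$ and $\iota=1$ for odd $n$. The function $\omega_0^{\rm ext}$ is $m$-fold symmetric, bounded by $2$, and equal to $\iota$ for $2R^{-2}<|x|<R/2$. Every $D_j$ has area $\pi$, so the integral of $\omega_0^{\rm ext}-\iota$ over the unit disc is $(-1)^n2\pi\delta\gamma$. By \eqref{eq:drift}, for $t\le T$ this integral is unchanged, and $\omega^{\rm ext}=\iota$ on $R^{-3/4}\le|x|\le R^{3/4}$. In this annulus the field
\[
W=K*\omega^{\rm ext}-\tfrac\iota2x^\perp-(-1)^n2\pi\delta\gamma K
\]
has zero curl, divergence, circulation and flux. By \eqref{eq:radial} it is bounded there by $CR^{3/4}$.

Hence $W_1-iW_2$ is holomorphic in $z=x_1+ix_2$. By symmetry, its Laurent series contains only the powers $z^{jm-1}$ with $j\ne0$. Cauchy's estimates on the two boundary circles show that, on $R^{-1/4}\le|x|\le R^{1/4}$, we have $|W|\le CR^{5/4-m/2}$, and $W$ has a stream function bounded by $CR^{3/2-m/2}$. Cut off this stream function, leaving it unchanged on $\mathcal A=\{R^{-1/5}<|x|<R^{1/5}\}$. The resulting field is bounded by $CR^{7/4-m/2}$.

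For odd $n$, the rotating frame removes the term $\frac12x^\perp$, and the reflection removes the sign $(-1)^n$ while preserving $D$. So in both cases, with $\vartheta=\one_{\Phi_t(D)}$,
\begin{equation}\label{eq:ufield}
u=K*\vartheta+P+e\quad\text{on }\mathcal A,\qquad P(x)=\frac{\delta\gamma\,x^\perp}{\max(|x|,R^{-1/5})^2}.
\end{equation}
Here $e$ is divergence free on $\R^2$, and $|e|\le R^{-m/4}$ because $m\ge12$. Since $\delta|\gamma|\le R^{-4}$, we also have $|\nabla P|\le1$.

\emph{Step 2: an energy estimate.} By \eqref{eq:drift}, the boundary of $\Phi_t(D)$ stays in $\mathcal A$. So $\vartheta$ solves the transport equation on all of $\R^2$ with the divergence-free velocity $K*\vartheta+P+e$. Likewise, the indicator function $\bar\vartheta$ of the rotating patch is transported by $U=K*\bar\vartheta+P$, and $|\nabla U|\le L+1$.

Let $\phi=\Delta^{-1}(\vartheta-\bar\vartheta)$ and $v=\nabla^\perp\phi$. Since $\vartheta-\bar\vartheta$ has mean zero, $v\in L^2$, and $v(0)=0$. We have $\partial_t\Delta\phi+\operatorname{div}(U\Delta\phi+(v+e)\vartheta)=0$. Testing with $\phi$ and using $v\cdot\nabla\phi=0$, we find
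\[
\frac12\frac d{dt}\|v\|_{L^2}^2=\int\partial_iU_j\,\partial_i\phi\,\partial_j\phi-\int\vartheta\,e\cdot\nabla\phi\le(L+1)\|v\|_{L^2}^2+\sqrt\pi R^{-m/4}\|v\|_{L^2}.
\]
As $e^{(L+1)T}\le R^{m/100}$, it follows that $\|v\|_{L^2}\le CR^{-0.24m}$. The curl of $v$ is bounded by $1$, so $\|v\|_{L^\infty}\le C\|v\|_{L^2}^{1/2}\le CR^{-0.12m}$.

The trajectories in the statement stay in $\mathcal A$, where their velocities are $U+v+e$ and $U$. By Gronwall's inequality, their distance is at most $CR^{-0.11m}\le R^{-m/10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Uniform bounds on the cylinder are scale-invariant bounds in the plane. This gives the estimates on $z^{(j)}$ and the finiteness of the length. Winding numbers are bounded because $\Gamma$ makes no net turn and the turns of $\Gamma'$ alternate. Locally, the boundary consists of one curve, of two curves at distance $w$, or of three graphs as in \eqref{eq:strands}. In the last case the gaps are $g_\mp(\xi)+wb(\pm\xi)$, whose fourth roots are uniformly Lipschitz. This proves (a). The patch is close to the disc when $r_1$ and $w$ are small. The upper bound in (b) follows from Theorem A.

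Let $t\ge T_1/2$. Since $T_{n+1}=2T_n$, there is $n\ge1$ with $T_n/2\le t\le T_n$. We use the normalization of Lemma \ref{lem:dec}, measure $\xi$ in the frame co-rotating with $D_n$, and write $N=N_n$. By the lemma and \eqref{eq:drift}, the lifted $\xi$-coordinates of corresponding trajectories of $\Phi$ and $\bar\Phi$ differ by less than $\frac12$, if $\Lambda$ is large.

The boundary of $\Omega_0$ contains the curve $q=N^{-k}\sin(2\pi Np)$, $|p|\le\frac12$. On it there are $N-1$ disjoint arcs, each joining a maximum to the next minimum. Fix one of them, and consider the time at which the $\bar\Phi$-trajectory of a point of this arc first leaves the box. By Proposition \ref{prop:rot}(ii), this time is continuous where $q\ne0$, and it tends to infinity as $q\to0$. At the two ends of the arc it is at most
\[
\lambda^{-1}k\log N\le T_n/2-\tau\le t-\tau .
\]
So the arc contains two points which leave exactly at time $t-\tau$, one through $q=1$ and one through $q=-1$. By Proposition \ref{prop:rot}(iii), their images under $\bar\Phi_t$ have $\xi>4$ and $\xi<-4$. Therefore $\xi$ varies by more than $7>2\pi$ along the image of the arc under $\Phi_t$. The $m$ rotated copies of this image then cover all polar angles.

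Return to the original scale. All these images are disjoint, and by \eqref{eq:drift} they lie in $\{r_n^2\le|x|\le r_n^{1/2}\}$. So every ray meets $\partial\Omega(t)$ in at least $N-1$ points of this annulus, and $|\partial\Omega(t)|\ge2\pi r_n^2(N-1)$. From $r_n=e^{-2T_n/(\epsilon_0m)}$ and $t\le T_n\le2t$ we get
\[
r_n^2\ge e^{-8t/(\epsilon_0m)},\qquad r_n^{1/2}\le e^{-t/(\epsilon_0m)},\qquad N-1\ge ce^{\lambda t/(2k)} .
\]
This proves the intersection count in (c). By \eqref{eq:m}, it also gives
\[
|\partial\Omega(t)|\ge ce^{\lambda t/(4k)} .
\]
For $t\le T_1/2$ the same bound follows from the isoperimetric inequality, after decreasing $c$.

Finally, the first side of the petal passes through the saddle $p=q=0$ and through the point $\xi=\zeta=0$ of the $n$-th block. Under $\bar\Phi$, in the co-rotating frame, the first point is at rest and the second has $\dot\xi\ge\frac18$. The image of the arc between them, suitably oriented, thus has winding number at least $(t/8-C)/(2\pi m)$.
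\end{proof}

\begin{remark}
The restriction to an annulus in (c) matters, because $\partial\Omega_0$ already meets every ray in each block. The annulus contains only a bounded number of blocks, so at time zero the average number of intersections in it is bounded.
\end{remark}

\section{Double exponential growth in infinite time}\label{sec:dexp}

In this section the vorticity is odd in both variables and equals $-\one_{\Omega(t)}$ in the quadrant $(0,\infty)^2$. This symmetry is preserved in time, and both axes are invariant.

\begin{theorem}\label{thm:dexp}
There is a bounded $C^\infty$ Jordan domain $\Omega_0\subset(0,\infty)^2$, whose closure meets the horizontal axis but not the vertical one, such that for all large $t$
\[
\exp\exp\Big(\frac2\pi t-\sqrt t\Big)\le|\partial\Omega(t)|\le\exp(Ce^{Ct}).
\]
\end{theorem}

The patch will trap infinitely many tiny bubbles of irrotational fluid against the axis. Their feet are drawn towards the origin. Since their areas are conserved, each bubble is eventually pushed upwards into a filament.

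We take $\Omega_0\subset B_0(1)$, put $\kappa=2/\pi$, and define the strain at depth $\sigma$ by
\[
S(\sigma)=S(\sigma,t)=\frac4\pi\int_{\Omega(t)\setminus B_0(e^{-\sigma})}\frac{y_1y_2}{|y|^4}\,dy .
\]
This function is continuous and nonnegative. It is nondecreasing and $\kappa$-Lipschitz in $\sigma$, and $S(0)\le1$. We recall the following form of the key lemma of \cite{KS}, in our sign convention.

\begin{lemma*}[{Zlato\v s \cite[Lemma 2.1]{Z}}]
For $x\in(0,\infty)^2$ and $j=1,2$, with an absolute constant $C$,
\[
\Big|(-1)^j\frac{u_j(x)}{x_j}-S(-\log|x|)\Big|\le C\Big(1+\log\frac{x_1+x_2}{x_j}\Big).
\]
\end{lemma*}

Set $\sigma_j=-\log x_j$ and $s=\sigma_1-\sigma_2=\log(x_2/x_1)$. Since $S$ is Lipschitz, trajectories satisfy
\begin{equation}\label{eq:key}
|\dot\sigma_1-S(\sigma_1)|\le C_0(1+s_+),\qquad|\dot\sigma_2+S(\sigma_2)|\le C_0(1+s_-)
\end{equation}
with an absolute constant $C_0$. The next lemma follows the shrinking region argument of \cite{Z}. We use a different region because we need the rate $e^{\kappa t}$ with no loss in the exponent.

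\begin{lemma}\label{lem:alpha}
There is an absolute constant $\ell\ge1$ with the following property. Let $a=e^{-2-2\ell}$ and suppose that $\Omega_0\supset(a,e^{-2})\times(0,e^{-2})$. Then there is a $C^1$ function $\alpha$ such that $\alpha(0)=-\log a$ and, for all $t\ge0$,
\begin{equation}\label{eq:alpha}
\alpha(t)\ge e^{\kappa t},\qquad0\le\dot\alpha\le S(\alpha)-2C_0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $M\ge2$ with $\kappa M(M-1)\ge(M+1)C_0$. For constants $C_1$ and $\ell$ to be chosen, define
\[
\dot\beta=S(\beta)+C_1,\qquad\beta(0)=2,\qquad\alpha=\beta+\ell(1+e^{\kappa t}),
\]
\[
\mathcal R_t=\{\beta+Ms_+<\sigma_1<\alpha-Ms_+\}.
\]
Then $\mathcal R_0\subset\Omega_0$.

Suppose that $\mathcal R_t\subset\Omega(t)$. Let $\beta\le\sigma\le\alpha$ and $\mu=\min(\sigma-\beta,\alpha-\sigma)$. A point with $|x|=e^{-\sigma}$ has $\sigma\le\sigma_1\le\sigma+s_++1$, so it lies in $\mathcal R_t$ if $(M+1)s_++1<\mu$. Hence $\partial_\sigma S\ge\kappa-Ce^{-\mu/(M+1)}$. Integrating, we obtain
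\begin{equation}\label{eq:full}
S(\sigma)-S(\beta)\ge\kappa(\sigma-\beta)-C_2\qquad(\beta\le\sigma\le\alpha).
\end{equation}
We choose $C_2=C_2(M)$ so that this holds even with $C_2-1$ in place of $C_2$.

Conversely, we claim that if \eqref{eq:full} holds on $[0,t_1]$, then $\mathcal R_t\subset\Omega(t)$ on $[0,t_1]$. By continuity, the claim implies \eqref{eq:full} for all time. Take
\[
C_1=MC_2+2(M+1)C_0+1,\qquad\kappa\ell=2C_1+C_2 .
\]
Then \eqref{eq:full} gives
\begin{equation}\label{eq:adot}
\dot\alpha=S(\beta)+C_1+\kappa(\alpha-\beta)-\kappa\ell\le S(\alpha)-C_1,
\end{equation}
so the lemma follows from the claim.

The set $\mathcal R_t$ is where the four functions $\beta-\sigma_1$, $\sigma_1-\alpha$, $\beta+Ms-\sigma_1$ and $\sigma_1+Ms-\alpha$ are negative. It suffices to show that each of them has positive derivative along trajectories at the points of $\partial\mathcal R_t$ where it vanishes. Indeed, backward trajectories then cannot leave these sets, and $\mathcal R_t\subset\Phi_t(\mathcal R_0)$.

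Where one of the first two functions vanishes we have $s\le0$, and its derivative is at least $C_1-C_0$ by \eqref{eq:key} and \eqref{eq:adot}. Where one of the last two vanishes we have $s\ge0$. There, \eqref{eq:full} and \eqref{eq:key} give
\[
S(\sigma_1)\ge\kappa Ms-C_2,\qquad\dot s\ge S(\sigma_1)-C_0(2+s).
\]
For the fourth function we also have $S(\alpha)\le S(\sigma_1)+\kappa Ms$. In both cases the derivative is therefore at least
\[
C_1+\kappa M(M-1)s-MC_2-(M+1)C_0(2+s)\ge1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dexp}]
Let $n_0$ be large. For $n\ge n_0$ set $J_n=[\frac a2+\frac1{n+1},\frac a2+\frac1n]$ and $\mu_n=\log\log\log n$. Let $\chi_n$ be the affine copy on $J_n$ of a fixed smooth bump which is positive inside its interval and flat at the ends. Since $\mu_n\to\infty$, there is a $C^\infty$ function $g\ge0$ on $[\frac a4,\frac12]$ which equals $n^{-\mu_n}\chi_n$ on each $J_n$, vanishes on $[a,e^{-2}]$, and is small and positive near the two ends.

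Let $\Omega_0\subset B_0(1)$ be a smooth Jordan domain containing the rectangle of Lemma \ref{lem:alpha}, whose lower boundary is the graph $x_2=g(x_1)^4$, and whose remaining boundary lies in the open quadrant. Near the horizontal axis the vorticity is locally constant off the graphs $\pm g^4$. So it is $1$-regular, and Theorem A gives the upper bound.

Let $A_n$ be the arc of $\partial\Omega_0$ over $J_n$, and let $E_n$ be the bubble between $A_n$ and the axis. For $n_0$ large, $A_n\subset\{x_2<x_1<a\}$ and $|E_n|\ge n^{-5\mu_n}$.

\medskip
\noindent\textbf{Claim 1.} If $|E_n|>e^{-2\alpha(t_0)}$, then some particle starting on $A_n$ has $\sigma_1=\sigma_2\le Ce^{\kappa t_0}$ at time $t_0$.
\medskip

By \eqref{eq:key} and \eqref{eq:alpha}, a particle from $A_n$ satisfies $\sigma_1\ge\alpha$ as long as $x_2\le x_1$. If it then reaches the diagonal, it has $\dot s\ge2S(\alpha)-2C_0>0$ there.

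Let $O$ be the set of points of $A_n$ which stay strictly below the diagonal during $[0,t_0]$. It is relatively open and contains the endpoints. If $O=A_n$, then the boundary of $\Phi_{t_0}(E_n)$ lies in the triangle $\{0\le x_2\le x_1\le e^{-\alpha(t_0)}\}$. Then so does $\Phi_{t_0}(E_n)$ itself, whose area is too large. Hence $O$ has a boundary point in $A_n$. This particle satisfies $s\le0$ on $[0,t_0]$, with equality at some time. Since $\dot s>0$ at that time, the time is $t_0$. Finally, $\dot\sigma_1\le\kappa\sigma_1+1+C_0$ on $[0,t_0]$ and $\sigma_1(0)\le\log(2/a)$. This gives the bound on $\sigma_1(t_0)$ and proves Claim 1.

Next, let $d(t)=\kappa\alpha+1-S(\alpha)\ge0$, which measures how far the strain is from being maximal. By \eqref{eq:alpha} we have $\frac d{dt}(e^{-\kappa t}\alpha)\le e^{-\kappa t}(1-d)$. Since $\alpha>0$, it follows that
\begin{equation}\label{eq:def}
\int_0^\infty e^{-\kappa t}d(t)\,dt<\infty .
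\end{equation}
Also, as $S$ is nondecreasing and $\kappa$-Lipschitz,
\begin{equation}\label{eq:lower}
S(\sigma)\ge\kappa\min(\sigma,\alpha)-d\qquad\text{for all }\sigma .
\end{equation}

\medskip
\noindent\textbf{Claim 2.} There is $\nu>0$ such that the particle of Claim 1 satisfies, for all $H>0$ and $t\ge t_0+H$,
\[
\sigma_2(t)\le Ce^{\kappa t_0-\nu H}+\int_{t_0}^{t_0+H}d(t')\,dt'+2e^{C_0(t-t_0)} .
\]
The constants do not depend on $n$, $t_0$ or $H$.
\medskip

When $s<0$, \eqref{eq:key} gives $\dot s\ge-C_0(2+s_-)$. Since $s(t_0)=0$, we get $2+s_-\le2e^{C_0(t-t_0)}$ for $t\ge t_0$. Hence $y=\sigma_2-2e^{C_0(t-t_0)}$ satisfies
\[
\dot y\le-S(\sigma_2)\le-S(y)\le0 .
\]
In particular $y\le Ce^{\kappa t_0}\le C\alpha$. So \eqref{eq:lower} gives $\dot y\le-\nu y+d$ as long as $y\ge0$, for a fixed $\nu>0$. We integrate this over $[t_0,t_0+H]$ and use that $y$ is nonincreasing. This proves Claim 2.

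Now let $t$ be large, and set $H=(4\kappa)^{-1}\log t$. The interval $[t-\sqrt t,t]$ contains $\lfloor\sqrt t/H\rfloor$ nonoverlapping intervals of length $H$. By \eqref{eq:def}, one of them, say $[t_0,t_0+H]$, satisfies
\[
\int_{t_0}^{t_0+H}d(t')\,dt'\le Ce^{\kappa(t_0+H)}\frac H{\sqrt t}\le Ce^{\kappa t_0}\,t^{-1/4}\log t .
\]
With this choice, the bound of Claim 2 is at most $t^{-c}e^{\kappa t_0}$, for a fixed $c>0$.

Let $N=\exp(e^{\kappa t_0}/\log^2t)$. For $n_0\le n\le N$ we have $\mu_n\le\log t$, and so
\[
|E_n|\ge\exp(-5e^{\kappa t_0}/\log t)>e^{-2\alpha(t_0)} .
\]
Both claims thus apply to all these $n$. Each arc $\Phi_t(A_n)$ has its endpoints on the axis and reaches the height $\exp(-t^{-c}e^{\kappa t_0})$, and these arcs overlap only at endpoints. Therefore, for large $t$,
\[
|\partial\Omega(t)|\ge(N-n_0)\exp(-t^{-c}e^{\kappa t_0})\ge\exp\Big(\frac{e^{\kappa(t-\sqrt t)}}{2\log^2t}\Big)\ge\exp\exp(\kappa t-\sqrt t),
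\]
where the last step uses $\kappa<1$.
\end{proof}

\end{document}
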